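\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Tree Factors in Tough Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every tree $T$ there is a constant $t$ such that every $t$-tough graph whose order is divisible by $|V(T)|$ has a $T$-factor. Consequently, constant toughness forces an $H$-factor if and only if $H$ is a forest. We also bound the number of bonds of a graph in terms of its effective resistances, which allows the local lemma to be applied to all cuts at once.
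\end{abstract}

\section{Introduction}

We begin with an informal account of the result and its proof; definitions and exact statements come afterwards. Chv\'atal's conjecture that sufficiently tough graphs are Hamiltonian has recently been proved \cite{Tough}, and by cutting up a Hamilton cycle one can tile such a graph with paths. Our main result, Theorem~\ref{main}, is that constant toughness forces a perfect tiling by any fixed tree $T$. We colour the host graph with the vertices of $T$ so that any two adjacent colour classes are joined by a perfect matching. To do this we extract dense pieces of the host graph one at a time, contract them to solve the divisibility problem between them, and then colour each piece at random. As the toughness does not grow with the order of the graph, Hall's condition cannot be checked by a union bound. We use the local lemma instead, with one event for each minimal cut, and Theorem~\ref{bonds} shows that there are few enough of these.

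Formally, a graph $G$ is \emph{$t$-tough} if, whenever $G-S$ is disconnected, it has at most $|S|/t$ components. An \emph{$H$-factor} of $G$ is a spanning subgraph made up of vertex-disjoint copies of $H$. We say that \emph{toughness forces an $H$-factor} if there is a constant $t=t(H)$ such that every $t$-tough graph of order divisible by $|V(H)|$ has one.

The problem of finding the factors that toughness guarantees goes back to Chv\'atal \cite{Chv}. Tutte's theorem gives a perfect matching in every $1$-tough graph of even order. Enomoto, Jackson, Katerinis and Saito \cite{EJKS} obtained regular factors, Win \cite{Win} obtained spanning trees of small maximum degree, and Hasanvand \cite{Has} obtained highly edge-connected spanning subgraphs of bounded degree. These results control degrees, but they do not prescribe the components of the factor. The theorem of \cite{Tough}, that $10^{29}$-tough graphs are Hamilton-connected, settles the case in which $H$ is a path. To our knowledge the problem was open for every other tree, including $K_{1,3}$.

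More is known when the host graph is random or pseudorandom. Tree factors were found in the random graph process by {\L}uczak and Ruci\'nski \cite{LuR}, and in random regular graphs of large constant degree by Diskin, Hoshen and Zhukovskii \cite{DHZ}, who also join colour classes by perfect matchings. Very recently, regular graphs with a large constant spectral ratio were shown to contain all spanning trees of bounded degree \cite{AKS}. Such graphs are tough \cite{Alon}. A tough graph, however, may have very unequal degrees, linear diameter and balanced separators of bounded size. We prove the following.

\begin{theorem}\label{main}
For every tree $T$ there is a constant $t$ such that every $t$-tough graph whose order is divisible by $|V(T)|$ has a $T$-factor.
\end{theorem}

Every forest is a spanning subgraph of a tree. On the other hand, there are graphs of arbitrarily large toughness and girth \cite{Alon}, and deleting $h$ vertices to adjust the order lowers the toughness by at most $h/2$. We therefore have a complete answer.

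\begin{corollary}
Toughness forces an $H$-factor if and only if $H$ is a forest.
\end{corollary}

Our second theorem needs a little more terminology. A \emph{bond} of a connected multigraph is the set of edges of a cut whose two sides are both connected. We regard each edge as a unit resistor.

\begin{theorem}\label{bonds}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a connected multigraph in which the effective resistance between any two vertices is at most $r$, and put $\lambda=Cr\log(2+1/r)$. Then for every edge $e$,
\[\sum_{B\ni e}\exp(-\lambda|B|)\le 1,\]
where the sum is over the bonds containing $e$.
\end{theorem}

This is a finite, quantitative form of a theorem of Easo, Severo and Tassion \cite{EST} on uniformly transient graphs, and one step of our proof is adapted from theirs. Related estimates for weighted graphs are given by Hartarsky, Severo and Teixeira \cite{HST}. What matters for us is that $\lambda$ is nearly linear in $r$ for small $r$. The proof of Theorem~\ref{main} does not use \cite{Tough}.

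\section{Preliminaries}

We write $C$ and $c$ for large and small positive constants that may change from line to line. They are absolute except in Section~\ref{seccomplete}. Loops created by a contraction are deleted. We freely use the Chernoff and bounded differences inequalities, the integrality of network flows, and the basic theory of electrical networks and uniform spanning trees \cite{LP}. We also need the following known results.

\begin{theorem}[Enomoto, Jackson, Katerinis, Saito \cite{EJKS}]\label{regular}
For even $d$, every $d$-tough graph with more than $d$ vertices has a $d$-regular spanning subgraph.
\end{theorem}

\begin{theorem}[Local lemma, see \cite{AS}]\label{lll}
Let $0<\sigma\le1/2$. Consider finitely many events $A$, each determined by a non-empty set $v(A)$ of variables from an independent family. If
\[\sum_{A:\,\xi\in v(A)}\Pr(A)e^{2\sigma|v(A)|}\le\sigma\]
for every variable $\xi$, then with positive probability no event occurs.
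\end{theorem}

This is the general local lemma with weights $\Pr(A)e^{2\sigma|v(A)|}$. The next statement is \cite[Corollary 1.5]{MSS}, for two parts, applied to the edge vectors of a graph.

\begin{theorem}[Marcus, Spielman, Srivastava \cite{MSS}]\label{mss}
Suppose that a connected multigraph has Laplacian $\mathcal L$ and that each edge has effective resistance at most $\delta\le1$. Then it has a spanning subgraph whose Laplacian lies between $\frac12(1-5\sqrt\delta)\mathcal L$ and $\frac12(1+5\sqrt\delta)\mathcal L$.
\end{theorem}

\begin{theorem}[Kir\'aly, Lau, Singh \cite{KLS}]\label{kls}
Consider a matroid on the edge set of a graph. If some convex combination of bases has degree at most $1$ at every vertex, then some base has maximum degree at most $2$.
\end{theorem}

\begin{theorem}[Mader \cite{Mad}]\label{split}
Let $v$ be a vertex of a multigraph with all degrees even. The edges at $v$ can be paired, and each pair $uv,vw$ replaced by $uw$, without changing the edge-connectivity between any two other vertices.
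\end{theorem}

\begin{theorem}[Thomassen \cite{Tho}]\label{orient}
Let $\Gamma$ be a $(2q^2+q)$-edge-connected multigraph and let $f\colon V(\Gamma)\to\Z$ satisfy $\sum_v f(v)\equiv|E(\Gamma)|\pmod q$. Then $\Gamma$ has an orientation in which each $v$ has out-degree congruent to $f(v)$ modulo $q$.
\end{theorem}

If $t$ is an integer and a $t$-tough graph has more than $t$ vertices, then every independent set $I$ satisfies
\begin{equation}\label{indep}
|N(I)|\ge t|I|.
\end{equation}
We write $\partial(Y)$ for the number, or total weight, of the edges leaving $Y$. A multigraph is \emph{$a$-expanding} if $\partial(Y)\ge a|Y|^{0.9}$ whenever $Y$ contains at most half of the vertices. Resistance bounds of the following kind are due to Benjamini and Kozma \cite{BeKo} and to Lyons, Morris and Schramm \cite{LMS}. We prove the version that we need.

\begin{lemma}\label{res}
If a multigraph is $a$-expanding and each set $Y$ spans at most $b|Y|$ edges, where $b\ge a$, then all its effective resistances are at most $Cb/a^2$.
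\end{lemma}

\begin{proof}
Send a unit current between two vertices, and list the vertices $v_1,\dots,v_n$ in order of decreasing potential $\varphi$. Call the potential drop along an edge its length. For $j\le n/2$ put $j'=\min\{2j,\lfloor n/2\rfloor+1\}$ and $A=aj^{0.9}$. If $\varphi(v_{j'})<\theta<\varphi(v_j)$, then at least $A$ edges leave $\{\varphi>\theta\}$. Their lengths sum to $1$, so at least $A/2$ of them have length at most $2/A$. When $\theta>\varphi(v_{j'})+2/A$, these short edges have both ends among $v_1,\dots,v_{j'}$. Integrating over $\theta$ gives
\[\Bigl(\varphi(v_j)-\varphi(v_{j'})-\frac2A\Bigr)\frac A2\le 2bj\cdot\frac2A ,\]
so $\varphi(v_j)-\varphi(v_{j'})\le10ba^{-2}j^{-0.8}$. Now sum over powers of two $j$, and argue in the same way from the other end of the list.
\end{proof}

\section{Theorem \ref{main}}

In this section we deduce Theorem~\ref{main} from three results that are proved in Sections~\ref{seccomplete} and~\ref{secrest}. The \emph{double} $\widetilde H$ of a graph $H$ has vertex set $V(H)\times\{0,1\}$, with $(u,0)$ joined to $(v,1)$ whenever $u$ and $v$ are adjacent in $H$. The absolute constants $\Delta$ and $c_0$ below are fixed in Section~\ref{secclusters}.

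\begin{definition}
A set $X\subseteq V(G)$ is a \emph{$K$-cluster} if $|X|>K$, the graph $G[X]$ is $K$-tough, and $G[X]$ has a spanning subgraph $H_X$ of maximum degree at most $\Delta$ whose double is $c_0$-expanding.
\end{definition}

\begin{lemma}\label{clusters}
For every $K$ there is $K'$ such that every non-empty graph $G$ with independence number $\alpha(G)\le|V(G)|/K'$ contains a $K$-cluster.
\end{lemma}

\begin{lemma}\label{connect}
Let $q\ge2$, let $G$ be $4q$-tough, and let $\mathcal P$ be a partition of $V(G)$ into parts of size at least $4q$. Then there are a subgraph $J$ of maximum degree at most $2$ and a family $\mathcal B$ of subsets of $E(J)$, each of size at least $cq$, such that
\begin{enumerate}
\item[(i)] $\sum_{B\in\mathcal B,\,B\ni e}\exp(-C|B|(\log q)/q)\le1$ for every edge $e$;
\item[(ii)] any set of edges that meets every member of $\mathcal B$ forms a connected graph on $\mathcal P$ when the parts are contracted.
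\end{enumerate}
\end{lemma}

Let $T$ have vertex set $\{1,\dots,k\}$, where $k\ge2$ and $1$ is a leaf adjacent to $2$. We call the vertices of $T$ \emph{colours}. Put $Q=2(20k)^2+20k$, and choose constants
\[1/Q\gg\eps\gg p\gg1/d\gg1/K\gg1/t\]
from left to right. We take $\eps^{-1/2}$, $1/p$, $K$ and $t$ to be integers, and $d=m^2$ with $m$ a multiple of $20kp^{-3}\eps^{-1/2}$. From now on a cluster means a $K$-cluster, and $c_1=c_0/(80\Delta)$.

The third result extends a sparse partial colouring to the whole of a cluster. In it, $s_{ab}(v)$ is the weight that a vertex $v$ of colour $a$ already receives from vertices of colour $b$ outside the cluster.

\begin{theorem}\label{complete}
Let $X$ be a cluster, $F$ a $d$-regular spanning subgraph of $G[X]$, and $U_0\subseteq U\subseteq X$. Let $Z=X\setminus U$ be coloured, with classes $Z_1,\dots,Z_k$. For each ordered pair $a,b$ of adjacent colours, let $s_{ab}$ be a function on $X$ that vanishes outside $Z_a$. Suppose that the following hold.
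\begin{enumerate}
\item[(P1)] Every vertex of $X$ has at most $\eps d$ $F$-neighbours outside $U_0$.
\item[(P2)] $H_X[U]$ is connected and not bipartite. Any cut of its double with at least $y$ vertices of $U_0\times\{0,1\}$ on each side has at least $c_1y^{0.9}$ edges.
\item[(P3)] Each $Z_a$ contains a set of \emph{hubs}, at which all $s_{ab}$ vanish, and every vertex of $X$ has between $pd/4$ and $2pd$ $F$-neighbours in this set.
\item[(P4)] The $s_{ab}$ take values in $\{0,\frac1{20},\dots,\frac{10}{20}\}\cup\{1\}$. The set $Z^*$ of vertices at which the value $1$ occurs has size at most $k$.
\item[(P5)] There are integers $n_1,\dots,n_k$ with sum $|X|$ such that, for adjacent $a,b$,
\[n_a-n_b=\delta_{ab}(X):=\sum_{v\in X}\bigl(s_{ab}(v)-s_{ba}(v)\bigr).\]
\end{enumerate}
Then the colouring extends to $X$, and the edges of $G[X]$ can be given non-negative weights, so that for adjacent $a,b$ each vertex $v$ of colour $a$ has total weight $1-s_{ab}(v)$ on its edges to colour $b$.
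\end{theorem}

Now let $G$ be $t$-tough, with order $n$ divisible by $k$. We may assume that $n>t$, since otherwise $G$ is complete. We will colour $G$ so that any two adjacent colour classes are joined by a fractional perfect matching. They are then joined by a perfect matching, and since $T$ is a tree, the union of these $k-1$ matchings is a $T$-factor.

Remove disjoint clusters from $G$ for as long as possible, and let $L$ be the set of remaining vertices. In each cluster fix a $d$-regular spanning subgraph $F$, using Theorem~\ref{regular}. By Lemma~\ref{clusters} and (\ref{indep}), the neighbourhoods of the vertices of any $A\subseteq L$ cover at least $t|A|/K'\ge(d+1)|A|$ vertices. By Hall's theorem we can therefore direct $d+1$ edges out of each vertex of $L$ so that all in-degrees are at most one. The directed cycles are then vertex-disjoint, and we destroy them all by deleting one arc out of each vertex of $L$. Each $x\in L$ now has $d$ \emph{children}, each vertex has at most one parent, and every maximal directed path ends in a cluster.

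We choose the partial colourings by applying the next lemma twice. A vertex $(v,i)$ of a double carries the label of $v$.

\begin{lemma}\label{label}
Let $r\le Q+k+1$. Let $\mathcal A$ be a family of vertex sets of size at least $d/2$, with each vertex in at most $d^2$ of them. Suppose that for some of $r$ labels $j$ we are given a pair $J_j,\mathcal B_j$ from Lemma~\ref{connect} with $q=d$. Then we can give each vertex at most one label so that
\begin{enumerate}
\item[(a)] each label occurs between $p|A|/2$ and $2p|A|$ times in each $A\in\mathcal A$;
\item[(b)] in each bond of size at least $80\Delta$ of any $\widetilde H_X$, at most a quarter of the edges have a labelled end;
\item[(c)] each $B\in\mathcal B_j$ contains an edge with both ends labelled $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Label the vertices independently, using each label with probability $p$. We apply Theorem~\ref{lll} with $\sigma=p^3$. Part (a) fails for $A$ with probability at most $2re^{-p|A|/8}$, so these events contribute at most $2rd^2e^{-pd/20}$ to the sum at any vertex.

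If (b) fails for $B$, then at least $|B|/(8\Delta)$ of at most $2|B|$ vertices of $X$ are labelled. As $rp\le\sqrt p$, this has probability at most $4^{|B|}p^{|B|/(16\Delta)}$. By Lemma~\ref{res}, Theorem~\ref{bonds} applies to $\widetilde H_X$ with an absolute constant $\lambda$. The contribution is therefore at most $2\Delta(Cp^{1/(16\Delta)})^{80\Delta}\le p^4$.

Each $B\in\mathcal B_j$ contains a matching of size at least $|B|/3$, so (c) fails for $B$ with probability at most $e^{-p^2|B|/3}$. By Lemma~\ref{connect}, these events contribute at most $2re^{-cp^2d}$. The three contributions sum to less than $\sigma$.
\end{proof}

Let $s_0=\lceil(80\Delta/c_0)^{10/9}\rceil$, so that any bond of $\widetilde H_X$ with fewer than $80\Delta$ edges has a side with at most $s_0$ vertices. Let $\mathcal A$ consist of the set of children of each $x\in L$ and, for each vertex $v$ of a cluster $X$, the set $N_F(v)$ and the set of vertices within distance $s_0$ of $N_F(v)$ in $H_X$.

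First apply Lemma~\ref{label} with a single label, and call the vertices that receive it \emph{marked}. For each $x\in L$ fix distinct marked children $x^0,\dots,x^Q$. For $1\le j\le Q$ let $W_j(x)$ be the path $x,x^j,(x^j)^0,((x^j)^0)^0,\dots$, stopped when it reaches a cluster. If $x$ lies in a cluster, let $W_j(x)$ consist of $x$ alone. A vertex of $W_j(x)$ other than the first determines both $x$ and $j$: we climb from it through parents until we are at a vertex not of the form $u^0$.

Let $\mathcal P_j$ partition $V(G)$ according to the cluster in which $W_j(x)$ ends, and take $J_j,\mathcal B_j$ from Lemma~\ref{connect}. Apply Lemma~\ref{label} again, with labels $0,\dots,Q,h_1,\dots,h_k$, after adding to $\mathcal A$ the unmarked part of each $N_F(v)$. From now on, labels refer to this second application.

Let $W$ be the multigraph formed by taking, for each $1\le j\le Q$, the edges of $J_j$ with both ends labelled $j$ and the paths $W_j(x)$ with $x$ labelled $j$. Its maximum degree is at most $5$. By (c), each $j$ contributes an edge to every cut that separates two clusters and splits none. A maximum bipartite subgraph of $W$ retains at least half of every cut, since otherwise we could enlarge it by exchanging the two classes on one side (as observed in \cite{Tho2}). Replace $W$ by this subgraph, and give its two classes the colours $1$ and $2$.

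Now duplicate each edge of $W$, contract the clusters, and apply Theorem~\ref{split} at each vertex of $L$. We obtain a family of trails, each joining two clusters and having its interior in $L$, which form a $Q$-edge-connected multigraph $\Gamma$ on the clusters. Each edge of $W$ is used at most twice. If there is only one cluster, then $\Gamma$ is a single vertex.

We next describe the rest of the partial colouring. In each cluster, the unmarked vertices labelled $h_a$ receive colour $a$ and are the hubs. Each $x\in L$ has at least $pd/2-Q-1$ children with label $0$ outside $W$. We \emph{select} $20k$ of them and use each colour on $20$. In a cluster $X$, let $U_1$ be the set of vertices that are neither marked nor labelled, and let $U_0$ be the set of vertices at distance more than $s_0$ from $X\setminus U_1$ in $H_X$. By (a), each vertex has at most $CQpd\le\eps d$ $F$-neighbours outside $U_0$, and the numbers of hubs are as in (P3).

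To obtain (P2), let $Y\subseteq U_1\times\{0,1\}$, and let $E_0$ be the set of edges leaving $Y$ in the double of $H_X[U_1]$. The cut of $\widetilde H_X$ defined by $Y$ is a disjoint union of bonds. By (b), each such bond of size at least $80\Delta$ has at least half of its edges in $E_0$. The bonds that meet $E_0$ therefore have total size at most $80\Delta|E_0|$. Each of the other bonds has a connected side with at most $s_0$ vertices, and each of its edges has an end outside $U_1\times\{0,1\}$, so this side misses $U_0\times\{0,1\}$. Taking the symmetric difference of $Y$ with all these sides gives a set that agrees with $Y$ on $U_0\times\{0,1\}$ and is left by at most $80\Delta|E_0|$ edges of $\widetilde H_X$. Hence $|E_0|\ge c_1y^{0.9}$ if both $Y$ and its complement contain $y$ vertices of $U_0\times\{0,1\}$.

In particular, $U_0$ lies in one component of $H_X[U_1]$, and this component is not bipartite. Let $U$ be its vertex set. Then (P1) and (P2) hold. We colour the remaining vertices of $X\setminus U$ and of $L$ arbitrarily.

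For each edge $ab$ of $T$ we now put weights on some edges between the colours $a$ and $b$, none of them inside a cluster, so that each vertex of $L$ with one of these colours has total weight $1$. The totals at the vertices of the clusters define $s_{ab}$ and $s_{ba}$. If $L$ has $\ell_a$ vertices of colour $a$, then counting the weight from both sides gives
\begin{equation}\label{total}
\sum_X\delta_{ab}(X)=\ell_b-\ell_a .
\end{equation}

Suppose first that $ab$ is not the edge $12$. Go through the vertices of $L$ with colour $a$ or $b$, parents before children. At each, put weight $1/2$ on the edges to one or two selected children of the other colour, so that its total is $1$. The weighted edges form disjoint paths with their ends in clusters. Regard these paths as edges or loops on the set of clusters, and delete cycles until a forest remains. Root each component of the forest, and reweight each of its paths alternately with $0$ and $1$, starting with $0$ at the end nearer the root. Each cluster now meets at most one edge of weight $1$ and an even number of edges of weight $1/2$. In particular $\delta_{ab}(X)$ is an integer.

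For the edge $12$, choose an orientation of $\Gamma$. Each time a trail steps from colour $1$ to colour $2$, add $1/20$ to the weight of the edge used. A passage through a vertex of $L$ contributes $1/20$ to its total, whichever way the trail is oriented. Going through $L$ as before, bring the totals up to $1$ by putting weight $1/20$ on edges to selected children. We do this in the same way for all orientations. A vertex of a cluster receives at most $10/20$, and hubs receive nothing, so (P3) and (P4) hold.

It remains to choose the orientation. A trail with an end of colour $1$ in $X$ contributes $1/20$ to $\delta_{12}(X)$ if it leaves $X$, and $0$ if it enters. For an end of colour $2$ the contributions are $0$ and $-1/20$. Thus
\[20\,\delta_{12}(X)=\gamma(X)+d^+_\Gamma(X),\]
where the integer $\gamma(X)$ does not depend on the orientation. For $a\ge3$, the equations in (P5) prescribe an integer value $\nu_a(X)$ for $n_a-n_2$. They have an integer solution exactly when
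\[\rho(X):=|X|-\sum_{a\ge3}\nu_a(X)-\delta_{12}(X)\]
is a multiple of $k$. This prescribes $d^+_\Gamma(X)$ modulo $20k$. By (\ref{total}), for every orientation
\[\sum_X\rho(X)=n-|L|-\sum_{a\ne2}(\ell_2-\ell_a)=n-k\ell_2 .\]
As this is a multiple of $k$, the prescribed residues sum to $|E(\Gamma)|$ modulo $20k$. Theorem~\ref{orient} gives an orientation for which (P5) holds in every cluster.

Finally, apply Theorem~\ref{complete} to each cluster. Together with the weights above, this gives the required fractional perfect matchings, and Theorem~\ref{main} follows.

\section{Theorem \ref{complete}}\label{seccomplete}

We first solve the problem with a fractional colouring of $U$. We then round this colouring at random, in such a way that the error on a set depends only on random choices made near its boundary. In this section $C$, $c$ and the constants in $O(\cdot)$ may depend on $k$, while $C_p$ and $c_p$ may also depend on $p$. We write $H=H_X[U]$ and $D=d^{k+1}$.

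\subsection{A fractional solution}

For adjacent colours $a,b$ let $A_{ab}=U\cup\{z\in Z_a: s_{ab}(z)<1\}$. A \emph{weighting} is a system of numbers $w_{ab}(u,v)=w_{ba}(v,u)\ge0$, defined for edges $uv$ of $G$ with $u\in A_{ab}$ and $v\in A_{ba}$.

\begin{lemma}\label{fractional}
Let $w^\circ$ be a weighting with values in $\frac1d\Z$ and with all sums $\sum_vw^\circ_{ab}(u,v)$ at most $\eps$. Then there are a weighting $w$ and probability vectors $x(u)=(x_1(u),\dots,x_k(u))$, with $x_a=1$ on $Z_a$ and $x_a\ge1/(4k)$ on $U$, such that
\begin{equation}\label{exact}
\sum_vw_{ab}(u,v)=x_a(u)-s_{ab}(u)\qquad(u\in A_{ab}).
\end{equation}
Moreover $w^\circ\le w\le w^\circ+C/d$, and every non-zero value of $w$ is at least $1/D$.
\end{lemma}

\begin{proof}
A \emph{copy} is a homomorphism from $T$ to $G[U]$. Let $T_{ab}$ be the component of $T-a$ containing $b$. For $z\in Z_a$, a \emph{$(z,b)$-branch} is a homomorphism from $T_{ab}$ to $G[U]$ that sends $b$ to a neighbour of $z$. If copies and branches are given weights, the \emph{load} of $u\in U$ is the total weight of those that use $u$, counted with multiplicity.

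We will find non-negative weights such that every load is $1$ and the $(z,b)$-branches have total weight $1-s_{ab}(z)-\sum_{v\in Z}w^\circ_{ab}(z,v)$. For $u\in U$ we then let $x_a(u)$ be the weight with which $a$ is sent to $u$. We let $w_{ab}(u,v)$ be the weight with which $(a,b)$ is sent to $(u,v)$, where a $(z,b)$-branch counts as sending $a$ to $z$. Inside $Z$ we put $w=w^\circ$. This gives (\ref{exact}).

For each $v\in X$ fix $d/2$ of its $F$-neighbours in $U$. Let $P$ be the linear map taking the unit vector $e_v$ to the uniform distribution on them, so that $\|Pf\|_\infty\le2\|f\|_\infty$. To \emph{grow} a partial copy or branch is to extend it one vertex at a time, dividing its weight according to $P$.

We start with three sets of weights. First, each homomorphism from $T$ to $F[U]$ gets weight $(1-\frac32\sqrt\eps)d^{1-k}/k$. We call these the \emph{basic copies}. Second, each value of $w^\circ$ on an edge not inside $Z$ is grown into copies or branches. Third, if $s_{ab}(z)<1$, the weight still needed on $(z,b)$-branches is a multiple of $1/d$ in $[\frac14,1]$. We divide it among the $F$-neighbours of $z$ in $U$, as evenly as possible in multiples of $d^{-2}$, and grow the shares into \emph{basic branches}. Each share lies between $1/(4d)$ and $3/d$. By (P1), the loads are now $1-g$, where
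\[g(u)=\tfrac32\sqrt\eps+O(\eps)\quad\text{and}\quad g(u)\in d^{-k}\Z .\]

Write $f\approx f'$ if $f-f'$ is the load of a signed weighting of the basic copies with all weights $O(\sqrt\eps\,d^{1-k})$. Such a change leaves each basic copy with weight at least $d^{1-k}/(2k)$, so it suffices to add a load that is $\approx g$.

Let $f$ be supported on $U$, with $\|f\|_\infty=O(\sqrt\eps)$. Growing copies from $f$ at a vertex $a$ of $T$ shows that $\sum_bP^{\dist(a,b)}f\approx0$. Comparing this relation for $f$ at the vertex $1$ with the relation for $Pf$ at the vertex $2$ gives $f\approx P^2f$. If the two sides of the bipartition of $T$ have sizes $k_0$ and $k_1$, it follows that
\[k_0f+k_1Pf\approx0\approx k_1f+k_0Pf .\]
Hence $Pf\approx-f$. If $k_0\ne k_1$ we also get $f\approx0$, so $g\approx0$ and nothing need be added.

Suppose that $k_0=k_1$. Let $G'$ be $G[X\setminus Z^*]$ with the edges inside $Z$ deleted. Define $h=1$ on $Z\setminus Z^*$, and
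\[h=g/\sqrt\eps+P\mathbf 1_{Z\setminus Z^*}\quad\text{on }U .\]
Then $h$ takes values in $[1,2]\cap d^{-k}\Z$. We claim that there are weights $\omega$ on $E(G')$, with values in $[0,8/d]\cap\frac12d^{-k}\Z$, whose sum at each vertex $v$ is $h(v)$.

For this we first show that, for any $S$, at most $|S|/2$ vertices have degree less than $d/4$ in $G'-S$. Each such vertex has at least $d/2$ $F$-neighbours in $S$. We may therefore assume that $|S|\ge k$, and by (P1) at most $2\eps|S|$ of these vertices lie in $Z$. Those in $U$ include an independent set $I$ containing at least a $1/d$ fraction of them. By (\ref{indep}) in $G[X]$ we have $K|I|\le|S|+k+d|I|$, so they number at most $|S|/4$.

Now seek a flow in the double of $G'$ with supply $h$ on one side, demand $h$ on the other, and capacities $8/d$. One exists if $h(A)\le h(B)+8e/d$ for all vertex sets $A,B$, where $e$ counts the ordered adjacent pairs $(u,v)$ with $u\in A$ and $v\notin B$. Put $S=B\setminus A$. If $v\in A\setminus B$ has a neighbour $u\notin S$, then either $u\notin B$ and $(v,u)$ is counted, or $u\in A\cap B$ and $(u,v)$ is counted. These pairs are distinct, so
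\[8e/d\ge2|A\setminus B|-|S|\ge h(A)-h(B).\]
We take a flow with values in $d^{-k}\Z$ and average it over the two lifts of each edge. This proves the claim.

For each edge $uv$ of $G'$ inside $U$, send $(1,2)$ to $(u,v)$ with weight $\sqrt\eps\,\omega(uv)$ and grow. Since $Pf\approx-f$ and $k_0=k_1$, the total load added is $\approx\sqrt\eps\sum\omega(uv)(e_u+e_v)$.

For the other edges, let $j_{ab}=\sum_{i\in V(T_{ab})}(-1)^{\dist(b,i)}$. Since $k_0=k_1$, we have $\sum_bj_{ab}=1$, so each colour $a$ has a neighbour $b$ with $j_{ab}\ge1$. Fix one. For each edge $uz$ of $G'$ with $z\in Z_a$, add the $(z,b)$-branches grown from $e_u$ with weight $\sqrt\eps\,\omega(uz)/j_{ab}$, and subtract the same weight of those grown from $Pe_z$. This takes at most $4\sqrt\eps/d$ from any share of the basic branches. The total load added is $\approx\sqrt\eps\sum\omega(uz)(e_u-Pe_z)$. By the definition of $h$, the two additions together are $\approx g$, as required.

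The basic copies ensure that $x_a\ge1/(4k)$ on $U$. Apart from $w^\circ$ itself, the contributions to any value of $w$ total $O(1/d)$. Finally, a non-zero value of $w$ includes a value of $w^\circ$, or at least $c/d$ from basic copies or branches, or at least $\sqrt\eps\,d^{-k}/(2k)$ from $\omega$. It is therefore at least $1/D$.
\end{proof}

We now choose $w^\circ$. By the Chernoff bound and the local lemma, the hubs of each colour can be split into $m$ classes so that every vertex has between $pm/8$ and $4pm$ $F$-neighbours in each class. Fix a class, and divide each vertex of $X$ evenly among its neighbours in that class. A hub receives at most $8m/p$ in total, and at least $m/(8p)$ from $U_0$. We round this assignment, treating $U_0$ and its complement separately. Each vertex thus gets a \emph{$j$-th hub} of each colour, for $1\le j\le m$. Each hub is assigned at most $9m/p$ vertices, of which at least $m$ lie in $U_0$.

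For adjacent $a,b$, give weight $p^2/m$ to the edge from each vertex of $A_{ab}$ to each of its $m$ hubs of colour $b$, and likewise with $a$ and $b$ exchanged. Give weight $p^3$ to each ordered pair that is adjacent in $H$. Let $w^\circ_{ab}$ be the sum of these weights, and apply Lemma~\ref{fractional}. By (\ref{exact}), the totals $\sum_ux_a(u)$ satisfy the equations in (P5). These have a unique solution, so $\sum_ux_a(u)=n_a$.

\subsection{A random colouring}

Since $H$ is connected and not bipartite, the pairs joined by a path of length two form a connected graph on $U$. The cube of a connected graph has a Hamilton path \cite{Sek}. We can therefore order $U$ so that consecutive vertices are joined in $H$ by a walk of even length at most six. Cut this order into intervals $I_1,I_2,\dots$ of size between $16k^2$ and $32k^2$.

Independently for each $i$, round the vector $\sum_{u\in I_1\cup\dots\cup I_i}x(u)$ to an integer vector $y_i$ with the same mean and the same coordinate sum. We do this by rounding each of the first $k-1$ coordinates up or down. Put $y_0=0$, and note that the last vector needs no rounding. The numbers of vertices of each colour in $I_i$ will be given by $y_i-y_{i-1}$.

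Spreading the rounding error evenly over $I_i$ changes $x$ into probability vectors $x'$ with sum $y_i-y_{i-1}$. All their entries are at least $1/(8k)$, and $\E x'=x$. With probability $1/(8k)$, colour $I_i$ uniformly at random subject to the prescribed numbers. Otherwise use a distribution on colourings with these numbers, chosen to make the overall marginals $x'$. Such a distribution exists by the integrality of the transportation polytope. All choices for $I_i$ are made using one further independent variable.

We have the following properties. Colour $a$ is always used exactly $n_a$ times in $X$, and $u$ receives it with probability $x_a(u)$. Two vertices of $U$ receive two given distinct colours with probability at least $c$, and their colours are independent unless their intervals are equal or consecutive. Each variable affects at most two consecutive intervals, which we call its \emph{range}. Changing the variable does not change the number of vertices of any colour in its range.

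Fix an edge $ab$ of $T$. Let $\mathcal G$ be the bipartite graph with weights $w=w_{ab}$ whose left and right sides are disjoint copies of $A_{ab}$ and $A_{ba}$. It contains the double of $H$, with weights at least $p^3$. A vertex \emph{survives} if it is on the left and has colour $a$, or on the right and has colour $b$. The \emph{demand} $\dem(v)$ of a survivor is $1-s_{ab}(v)$ on the left and $1-s_{ba}(v)$ on the right. Other vertices have demand $0$. Put
\[w^*(u,v)=w(u,v)\,\frac{\mathbf 1[u,v\text{ survive}]}{\Pr(u,v\text{ survive})},\]
and write $\partial$ and $\partial^*$ for the weights of cuts under $w$ and $w^*$. Let $\err(v)$ be the demand of $v$ minus its $w^*$-degree if $v$ is on the left, and the negative of this if $v$ is on the right. We extend $\err$ and $\dem$ to sets by summation. Then $\E\err(v)=0$ by (\ref{exact}), and $\err(V(\mathcal G))=0$ always, by (P5).

For $1\le j\le m$, partition each side of $\mathcal G$ into \emph{cells} according to the $j$-th hub of each vertex on the opposite side. Contract the cells, and replace each edge of weight $w$ by $\lceil Dw\rceil\le2Dw$ parallel edges. Call the result $\Gamma_j$. Its degrees are at most $18Dm/p$, and by (P2) it is $c_pDm^{0.9}$-expanding. By Lemma~\ref{res}, its resistances are at most $C_pm^{-0.8}/D$. Let $\lambda$ be given by Theorem~\ref{bonds}. If $B$ is a bond of $\Gamma_j$ and $Y$ is the union of the cells on one side, then
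\begin{equation}\label{entropy}
\partial(Y)\ge c_pm^{0.9}\quad\text{and}\quad\lambda|B|\le C_pm^{-0.8}(\log d)\,\partial(Y).
\end{equation}

\begin{lemma}\label{good}
With positive probability the following hold for every edge $ab$ of $T$.
\begin{enumerate}
\item[(i)] $|\err(v)|\le Cp^3$ for every vertex $v$ of $\mathcal G$.
\item[(ii)] $|\err(Y)|\le2p^3\partial^*(Y)$ for every $j$ and every union $Y$ of cells of $\Gamma_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi(v)=\mathbf 1[v\text{ survives}]/\Pr(v\text{ survives})$. For each $u$ we forbid the event that $|\sum_vw(u,v)(1-\xi(v))|>p^3$, where the sum omits the edges of the double of $H$. The weights in this sum are at most $1/m$ and total at most $1$. By the bounded differences inequality, the event has probability at most $2e^{-c_pm}$. It involves at most $CD$ variables, and each variable is involved in at most $CD$ such events.

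Avoiding these events gives (i). Indeed $\dem(u)=\xi(u)\sum_vw(u,v)$, and $w^*(u,v)=\xi(u)\xi(v)w(u,v)$ for all but $O(1)$ vertices $v$. These vertices and the omitted edges contribute $O(p^3)$, since $w\le2p^3$ and $w^*\le Cw$.

For each bond $B$ of each $\Gamma_j$, with side $Y$, we forbid the event that
\[|\err(Y)|>p^3\partial(Y)\quad\text{or}\quad\partial^*(Y)<\partial(Y)/2 .\]
Edges inside $Y$ cancel in $\err(Y)$. So $\err(Y)$ is the difference between the demands of the left and right parts of $Y$, plus a signed sum of the weights $w^*$ on $B$.

A variable affects the difference of demands only if its range is split by the left or the right part of $Y$. In that case two consecutive vertices of the range are separated. The even walk between them lifts to a walk in $\mathcal G$ that crosses $B$. Thus $B$ contains an edge of the double of $H$ within distance six of the range. Such edges have weight at least $p^3$, so there are at most $C_p\partial(Y)$ of these variables, and each has effect $O(1)$.

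The effect of a variable on the weights in $B$ is at most $C$ times the $w$-weight of the edges of $B$ that meet its range. These effects are $O(1)$ and sum to $O(\partial(Y))$. Since $\E\err(Y)=0$ and $\E\partial^*(Y)=\partial(Y)$, the event has probability at most $3\exp(-c_p\partial(Y))$. It involves at most $C_pD\partial(Y)$ variables.

We apply Theorem~\ref{lll} with $\sigma=D^{-2}$. By (\ref{entropy}), the term belonging to $B$ is at most $\exp(-c_pm^{0.9})\exp(-\lambda|B|)$. A given variable is involved only if $B$ contains one of $O(D)$ particular edges of $\Gamma_j$. By Theorem~\ref{bonds}, the sum at any variable, over all events, is at most $CmD\exp(-c_pm^{0.9})\le\sigma$. So all the events can be avoided.

Finally, let $Y$ be any non-empty proper union of cells. For each component $Y'$ of $\Gamma_j[Y]$, each component of $\Gamma_j-Y'$ is a side of a bond, and these bonds partition the edges leaving $Y$. As the total error is zero, $\err(Y)$ is minus the sum of the errors of these sides. Summing the bounds for the bonds gives (ii).
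\end{proof}

\subsection{Hall's condition}

Fix a colouring as in Lemma~\ref{good}, an edge $ab$ of $T$, and a set $S$ of survivors. Let $Y_j$ be the union of the cells of $\Gamma_j$ whose hub lies in $S$, and let $M_j$ be the number of survivors in $S\triangle Y_j$. Hubs always survive, so each of these survivors is joined to its $j$-th hub by an edge of $w^*$-weight at least $p^2/m$ that leaves $S$. Over all $j$, an edge arises in this way at most twice. Hence $M_j\le2\partial^*(S)/p^2$ for some $j$.

By Lemma~\ref{good}(i), all $w^*$-degrees are at most $2$. So $\partial^*(Y_j)\le\partial^*(S)+2M_j$, and
\[|\err(S)|\le2p^3\partial^*(Y_j)+Cp^3M_j\le Cp\,\partial^*(S)\le\partial^*(S).\]
Now take $S=A\cup N(A)$, where $A$ is a set of left survivors and $N(A)$ is its set of surviving neighbours. Every edge of positive $w^*$-weight that leaves $S$ does so from $N(A)$, and therefore
\[\err(S)=\dem(A)-\dem(N(A))+\partial^*(S).\]
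It follows that $\dem(A)\le\dem(N(A))$. The two sides have the same total demand by (P5), so the weighted form of Hall's theorem gives edge weights that meet every demand exactly. This proves Theorem~\ref{complete}.

\section{Theorem \ref{bonds} and the remaining lemmas}\label{secrest}

\subsection{Counting bonds}

Let $e=xz$. For different bonds $B\ni e$, the events that a uniform spanning tree meets $B$ in $e$ alone are disjoint. It is therefore enough to show that each has probability at least $e^{-\lambda|B|}$. Fix $B$, with sides $X\ni x$ and $Y\ni z$, and put $\beta=|B|$ and $r'=\max\{1,r\}$. Writing $\tau$ for the number of spanning trees, the probability is $\tau(\Gamma_0)/\tau(\Gamma)$, where $\Gamma_0=\Gamma-(B\setminus\{e\})$.

Let $X_0$ be the set of ends of $B$ in $X$, and let $R$ be the resistance metric of $\Gamma[X]$. Reduce $\Gamma[X]$ to an equivalent network on $X_0$. Following \cite{EST}, we show that every cut of this network has conductance at least $1/(9r')$. The conductance is the energy of the harmonic function $h$ on $X$ that equals $0$ and $1$ on the two parts of $X_0$. If $h$ changes by at least $1/3$ along an edge, its energy is at least $1/9$. Otherwise $h$ takes a value in $[\frac13,\frac23]$, as $\Gamma[X]$ is connected. The function $\min\{h,1-h\}$, extended by zero to $Y$, vanishes at both ends of every edge of $B$. Its energy in $\Gamma$ is therefore at most that of $h$, and by Dirichlet's principle it is at least $1/(9r)$.

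Suppose that joining the pairs of $X_0$ with $R\le\theta$ leaves $i\ge2$ components. Then the pairs with $R>\theta$ have total conductance at least $i/(18r')$. By Foster's theorem, the sum over all pairs of conductance times $R$ is $|X_0|-1$. Integrating over $\theta$ shows that a minimum spanning tree of $(X_0,R)$ has length at most $18r'\beta$. Hence any list of vertices of $X_0$ can be visited, starting from $x$, in total length at most $36r'\beta$. The same holds in $Y$.

The expected number of tree edges in $B$ is at most $r\beta$, so $r\beta\ge1$. This bound persists when edges of $B\setminus\{e\}$ are deleted, because deletion can only raise the probability of each edge outside $B$. Let $M=\min\{\beta,\lceil2r\beta\rceil\}$. Repeatedly delete the least likely edge of $B\setminus\{e\}$ until $M$ edges of $B$ remain, and call the result $\Gamma_1$. Then
\[\frac{\tau(\Gamma_1)}{\tau(\Gamma)}\ge\prod_{i=M}^{\beta-1}\Bigl(1-\frac{r\beta}i\Bigr)\ge\exp\bigl(-2r\beta(1+\log(\beta/M))\bigr).\]

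Let $u_iv_i$, for $1\le i<M$, be the remaining edges of $B\setminus\{e\}$, with $u_i\in X$. By the matrix-tree theorem and the matrix determinant lemma, $\tau(\Gamma_1)/\tau(\Gamma_0)=\det(I+A)$, where $A$ is the Gram matrix of the unit currents from $u_i$ to $v_i$ in $\Gamma_0$. Each current runs from $u_i$ to $x$, along $e$, and from $z$ to $v_i$. Accordingly $A=A_X+\mathbf 1\mathbf 1^{\mathsf T}+A_Y$. The three terms are positive semidefinite, so
\[\det(I+A)\le M\det(I+A_X)\det(I+A_Y).\]
Now $I+A_X$ is the Gram matrix of the vectors obtained by appending the $i$-th unit vector to the current from $u_i$ to $x$. Order the $u_i$ along the route found above, put $u_0=x$, and take differences of consecutive vectors. Hadamard's inequality and the AM--GM inequality give
\[\det(I+A_X)\le\prod_{i}\bigl(2+R(u_{i-1},u_i)\bigr)\le(2+36r'\beta/M)^M ,\]
and likewise for $Y$. Altogether,
\[\log\frac{\tau(\Gamma)}{\tau(\Gamma_0)}\le2r\beta\Bigl(1+\log\frac\beta M\Bigr)+\log M+2M\log\Bigl(2+\frac{36r'\beta}M\Bigr).\]
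Since $\min\{1,2r\}\beta\le M\le\min\{1,3r\}\beta$, this is at most $Cr\log(2+1/r)\beta$. Theorem~\ref{bonds} follows.

\subsection{Proof of Lemma \ref{clusters}}\label{secclusters}

As in the work of Koml\'os and Szemer\'edi \cite{KS}, we choose a densest subgraph, with a slight preference for small ones. Here density is measured by the independence number. Let $\eta=1/40$, and choose a non-empty set $X$ that maximises $(|X|+|X|^{1-\eta})/\alpha(X)$. Then $|X|/\alpha(X)\ge K'/2$, and $\alpha(B)\ge\alpha(X)|B|/|X|$ for every $B\subseteq X$. From now on we work in $G[X]$.

If $I$ is independent, then deleting its closed neighbourhood $N[I]$ lowers the independence number by at least $|I|$. Hence
\begin{equation}\label{bind}
|N[I]|\ge K'|I|/2 .
\end{equation}
If $B_1,B_2,\dots$ are the components left by deleting a set $S$, then $\sum\alpha(B_i)\le\alpha(X)$. By the choice of $X$, this gives $\sum|B_i|(|B_i|^{-\eta}-|X|^{-\eta})\le2|S|$, and so
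\begin{equation}\label{multi}
\sum_{|B_i|\le2|X|/3}|B_i|^{1-\eta}\le C|S| .
\end{equation}
By (\ref{bind}), at most $4|S|/K'$ components have size at most $K'/4$. By (\ref{multi}), there are at most $1+C|S|(K')^{\eta-1}$ others. Thus $G[X]$ is $K$-tough and $|X|>K$ when $K'$ is large.

Let $\Gamma$ be the double of $G[X]$. We claim that for $S\subseteq V(\Gamma)$ and $1\le s\le|X|$, the components of $\Gamma-S$ of size at most $4s/3$ contain at most $C_1s^\eta|S|$ vertices in all, where $C_1\ge1$ is absolute. To see this, delete the projection of $S$ from $G[X]$. The larger sides of the bipartite components form an independent set $I$ with $|N[I]|\le2|I|+|S|$, so by (\ref{bind}) these components have at most $2|S|$ vertices. Any other component has a connected double, so it matters only if its size is at most $2s/3$. The claim now follows from (\ref{multi}).

Next we find weights $w_s$ on $E(\Gamma)$, with all degrees at most $Cs^{0.08}$, such that $\partial(Y)\ge|Y|$ whenever $|Y|\le s$. We use linear programming duality and the region growing method of Leighton and Rao \cite{LR}. Let $y$ be a non-negative function on the vertices. Let $\mu$ be a measure on the sets of size at most $s$ such that, for each edge $uv$, the sets separating $u$ from $v$ have measure at most $y(u)+y(v)$. Put $f(v)=\mu\{Y:v\in Y\}$. By duality it suffices to prove that $\sum f\le Cs^{0.08}\sum y$.

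Let $\phi=1/(2C_1s^\eta)$, and take an integer $R=O(\phi^{-1}\log 2s)$ with $(1+\phi)^R>4s/3$. For $\theta>0$ let $A=\{f>\theta\}$ and $S=\{y>\theta/(8R)\}$. If $v\in A\setminus S$ and $u$ is within distance $R$ of $v$ in $\Gamma-S$, then the sets containing both $u$ and $v$ have measure at least $3f(v)/4$. So there are at most $4s/3$ such vertices $u$.

Start with $\Gamma-S$. While some $v\in A$ remains, there is a ball $B$ around $v$ in the current graph, of radius less than $R$, with at most $\phi|B|$ outside neighbours. Delete the ball and these neighbours. Suppose that the balls contain $b$ vertices in all. They are components of the graph obtained from $\Gamma$ by deleting at most $|S|+\phi b$ vertices, so the claim gives $b\le(|S|+\phi b)/(2\phi)$. Thus $b\le|S|/\phi$ and $|A|\le3|S|/\phi$. Integrating over $\theta$, we obtain
\[\sum f\le\frac{24R}\phi\sum y\le Cs^{0.08}\sum y .\]

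Add the weights $s^{-0.1}w_s$ over all $s=2^{-i}|X|\ge1$ with $i\ge0$, multiply by a large number $M$, and round up. This gives an $(M/2)$-expanding multigraph with degrees at most $CM$. By Lemma~\ref{res}, its resistances are at most $\delta_0=C/M$.

We now halve it repeatedly, as in \cite{HO}, using Theorem~\ref{mss}. After $j$ steps the resistances are at most $\delta_j$, where $\delta_{j+1}=2\delta_j/(1-5\sqrt{\delta_j})$. Stop at the first $j$ with $\delta_j>10^{-4}$. The errors $5\sqrt{\delta_i}$ for $i<j$ sum to less than $1/5$. Hence the final Laplacian is within a factor of $2$ of $2^{-j}$ times the original, and $2^j=\Theta(M)$. The final multigraph therefore has bounded degrees and is $c$-expanding. Removing repeated edges and projecting to $X$ gives $H_X$, with absolute constants $\Delta$ and $c_0$. This proves Lemma~\ref{clusters}.

\subsection{Proof of Lemma \ref{connect}}

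We first find a subgraph $J$ of maximum degree at most $2$ that contains $q$ disjoint spanning trees of the contraction $G/\mathcal P$. This is in the spirit of \cite{Has,Win}. Consider the union of $q$ copies of the graphic matroid of $G/\mathcal P$. By the matroid union theorem, the rank of $E(G-S)$ is the minimum of $e+q(|\mathcal P|-|\pi|)$ over the partitions $\pi$ coarser than $\mathcal P$, where $e$ is the number of edges of $G-S$ between classes of $\pi$.

Let $S'$ consist of $S$ and one end of each of these $e$ edges. At most $|S'|/(4q)$ classes lie inside $S'$, and every other class contains a component of $G-S'$. Hence $|\pi|-1\le(|S|+e)/(2q)$, and the rank is at least $q(|\mathcal P|-1)-|S|/2$. Taking $S=\emptyset$ shows that each base is a union of $q$ disjoint spanning trees.

Given $y\colon V(G)\to[0,\infty)$, choose a base greedily, with cost $\max\{y(u),y(v)\}$ for the edge $uv$. It has at most $|\{y>\theta\}|/2$ edges of cost greater than $\theta$, so its degrees satisfy $\sum_vy(v)\deg(v)\le\sum_vy(v)$. By the minimax theorem, some convex combination of bases has all degrees at most $1$. Theorem~\ref{kls} now gives $J$.

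To construct $\mathcal B$ we contract dense subgraphs one after another, a device used for cuts in \cite{BK} and for factors in \cite{GM}. Our subgraphs have small resistances, like those of Alev, Anari, Lau and Oveis Gharan \cite{AALO}. Let $\Gamma=J/\mathcal P$, which is $q$-edge-connected. If it has at least two vertices, choose a minimal set $S$ with $|S|\ge2$ that spans at least $\frac q2(|S|-|S|^{0.9})$ edges. Such a set exists because $V(\Gamma)$ spans this many. By minimality, each non-empty $Y\subset S$ with $|Y|\le|S|/2$ sends at least
\[\tfrac q2\bigl(|Y|^{0.9}+|S\setminus Y|^{0.9}-|S|^{0.9}\bigr)\ge cq|Y|^{0.9}\]
edges to $S\setminus Y$. Every proper subset $Y$ of $S$ spans at most $q|Y|/2$ edges. If $|S|\ge3$, averaging over the deletion of one vertex shows that $S$ spans at most $3q|S|/2$. By Lemma~\ref{res}, the resistances of $\Gamma[S]$ are at most $C/q$, and this is clear when $|S|=2$.

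Put the bonds of $\Gamma[S]$ into $\mathcal B$, contract $S$, and repeat until one vertex remains. Contraction preserves $q$-edge-connectivity. Each edge belongs to just one of the graphs $\Gamma[S]$, so Theorem~\ref{bonds} gives (i). A set of edges that meets every member of $\mathcal B$ connects each $S$ in turn, which gives (ii). This proves Lemma~\ref{connect}.

\section{Conclusion}

We have determined the graphs $H$ for which toughness forces an $H$-factor. The result applies to any class in which connectivity controls toughness. For example, a $\kappa$-connected graph with no induced $K_{1,r+1}$ is $(\kappa/r)$-tough. So every sufficiently highly connected claw-free graph of suitable order has a $T$-factor, as does every graph of suitable order whose connectivity is at least $t(T)$ times its independence number.

We have made no attempt to optimise $t(T)$. It must grow with the maximum degree of $T$, since the $r$-th power of a long cycle is $r$-tough and $2r$-regular. The same graphs have linear diameter, so constant toughness does not force all spanning trees of bounded degree.

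Our proof uses the fact that all components of the factor are isomorphic. It does not show that constant toughness forces every spanning forest whose components have at most $k$ vertices, and we leave this as a question.

\end{document}
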